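\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{unnumberedremark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\M}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\SG}{\mathfrak S}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sQQ}{\mathsf{QQ}}
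\newcommand{\Spin}{\mathsf{3Spin}}
\newcommand{\ChowRel}{\mathsf{ChowRel}}
\newcommand{\CohRel}{\mathsf{CohRel}}
\newcommand{\rt}{\mathrm{rt}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\reg}{reg}

\begin{document}
\title[Exterior squares and Pixton's conjecture in Chow]
{Exterior Squares of Tautological Cycles\\ and Pixton's Conjecture in Chow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H10; Secondary 14C15, 14C25, 19E15}
\keywords{Moduli spaces of curves, tautological rings, $3$-spin relations,
Bloch--Beilinson conjecture, higher Chow groups, regulators}

\begin{abstract}
Canning, Kong, Pandharipande, Petersen, Pixton, and Schmitt found a
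tautological class $\sQ$ on $\Mbar_{2,14}$ which vanishes in cohomology
but is not a $3$-spin relation. By gluing two copies of it, Kong obtained
a class $\sQQ$ on $\Mbar_{4,27}$ which is not a $3$-spin relation either,
and which the Bloch--Beilinson conjecture predicts to be zero in Chow.
We prove this vanishing unconditionally, by showing that the exterior
square of $\sQ$ is rationally equivalent to zero. Pixton's conjecture
therefore fails in Chow in genus four, and in fact for all but finitely
many pairs $(g,n)$ with $g\ge4$. The rational equivalence comes from
the cross-ratio of four markings, viewed as a function on a
correspondence. To show that the resulting relation is nontrivial, we
compare a regulator integral, which has a definite sign, with its
counterparts at the finite primes, which vanish.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\noindent\textbf{1.1. The problem and the two classes.}
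The $3$-spin relations are an explicit system of linear dependencies
among the decorated boundary strata of $\Mbar_{g,n}$. Recent work on
their completeness has left the following question open:
\begin{center}
\begin{minipage}{.88\textwidth}
\centering\itshape
Is there, in small genus, a rational equivalence between tautological
cycles which the $3$-spin relations do not explain?
\end{minipage}
\end{center}
Let $\mathsf S_{g,n}$ be the strata algebra. It contains three ideals
\[
\Spin_{g,n}\subseteq\ChowRel_{g,n}\subseteq\CohRel_{g,n}.
\]
The last two are the kernels of the maps to the Chow ring and to
cohomology. The first was defined by A.\,Pixton \cite{Pix12}, and its
inclusion in the others was proved in \cite{PPZ,Janda}.
\emph{Pixton's conjecture} asserts that $\Spin_{g,n}=\ChowRel_{g,n}$.

In \cite[Definition~1.1]{CKPPPS}, a class $\sQ\in\mathsf S^9_{2,14}$ is
defined as an explicit combination of boundary strata. It generates
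the irreducible representation $[2^7]$ of the symmetric group
$\SG_{14}$, and by \cite[Theorems~1.2 and~1.3]{CKPPPS},
\begin{equation}\label{eq:Q}
\sQ\in\CohRel_{2,14},\qquad \sQ\notin\Spin_{2,14}.
\end{equation}
Its Chow class $[\sQ]$ was expected there to be nonzero, so that $\sQ$
itself would not contradict Pixton's conjecture. B.\,Kong \cite{Kong}
then considered
\begin{equation}\label{eq:QQ}
\sQQ:=\xi_*(\sQ\otimes\pi^*\sQ)\in\mathsf S^{19}_{4,27},
\end{equation}
where $\pi:\Mbar_{2,15}\to\Mbar_{2,14}$ forgets the last marking and
$\xi:\Mbar_{2,14}\times\Mbar_{2,15}\to\Mbar_{4,27}$ glues the last
markings of the two factors. He proved that $\sQQ\notin\Spin_{4,27}$,
and that the Bloch--Beilinson conjecture on the injectivity of the
Abel--Jacobi map over $\overline\Q$ implies $\sQQ\in\ChowRel_{4,27}$.
He left open whether this last statement can be proved unconditionally.

\medskip\noindent\textbf{1.2. The exterior square and the new relation.}
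Put $X:=\Mbar_{2,14}$, and let $R^*(X)\subseteq\CH^*(X)$ be its
tautological ring. Let $\eps\in\Q[\SG_{14}]$ be the central idempotent
of $[2^7]$, and set
\[
N:=\{\alpha\in\eps R^*(X):\ \alpha\text{ is homologically trivial}\}.
\]
Thus $[\sQ]\in N$.

\begin{maintheorem}[Vanishing of the exterior square]\label{intro:square}
The space $N$ is a single copy of $[2^7]$, in codimension $9$, and the
kernel of the exterior product
\[
\eps R^*(X)\otimes\eps R^*(X)\longrightarrow\CH^*(X\times X)
\]
is exactly $N\otimes N$. In particular,
\[
[\sQ]\times[\sQ]=0\quad\text{in }\CH^{18}(\Mbar_{2,14}\times\Mbar_{2,14}).
\]
\end{maintheorem}

\begin{maintheorem}[Incompleteness of the $3$-spin relations in Chow]
\label{intro:pixton}
The class $\sQQ$ lies in $\ChowRel_{4,27}$ and not in $\Spin_{4,27}$.
Moreover, $\Spin_{g,n}\ne\ChowRel_{g,n}$ whenever
\[
g\ge4\ \text{ and }\ n\ge27,\qquad\text{or}\qquad g\ge490\ \text{ and }\ n\ge0.
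\]
Hence Pixton's conjecture fails for all but finitely many pairs $(g,n)$
with $g\ge4$.
\end{maintheorem}

Both theorems are proved in Section~\ref{sec:relation}. The bound $490$
has not been optimized. The new relations are supported on the boundary,
so they say nothing about the Faber--Zagier relations on $\M_g$. We make
no claim about Pixton's conjecture in genera two and three.

\medskip\noindent\textbf{1.3. From a cross-ratio to a relation.}
The mechanism has a classical model. Let $p$ be a point of an elliptic
curve $E$, and place a function with divisor $2(p)+(-2p)-3(0)$ on the
diagonal of $E\times E$. With $a=(p)-(0)$, its divisor gives the relation
$6\,a\times a=0$. This is Weil reciprocity in the $K$-groups of
M.\,Somekawa \cite{Somekawa}. The relation is useful because the
coefficient $6$ is not zero.

On $X$ we use the function
\begin{equation}\label{eq:u}
u:=\frac{(x_1-x_2)(x_3-x_4)}{(x_1-x_3)(x_2-x_4)},
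\end{equation}
where $x_i\in\mathbb P^1$ is the image of the $i$th marking under the
canonical map. We place $u$ on a correspondence which projects onto the
local system $\V_{7,7}$. After applying $\eps$ to both factors, its
divisor becomes a sum of exterior products of tautological classes. This
gives a tensor $\mathbf t\in N\otimes N$ which maps to zero in
$\CH^*(X\times X)$. Since $N$ contains $[2^7]$ at most once,
Theorem~\ref{intro:square} reduces to showing that $\mathbf t\ne0$.

We do not compute $\mathbf t$. If it were zero, our function could be
completed to a higher Chow cycle on $X\times X$. Intersecting this cycle
with a suitable projector would give an element $r\in\Q^\times\otimes\Q$.
Because $X$ is smooth over $\Z$, all $p$-adic valuations of $r$ would
vanish. On the other hand, $\log|r|$ would be a nonzero multiple of
\begin{equation}\label{eq:intro-integral}
\int_{X(\C)}\log|u|\;\omega\wedge\overline\omega,
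\end{equation}
where $\omega$ is the holomorphic $17$-form attached to Igusa's cusp form
of weight ten. On each fiber over $\M_2$, this integral is a sum of
logarithmic energies. It is therefore nonzero, which is a contradiction.

\begin{unnumberedremark}[Related work]
The only earlier counterexample to Pixton's conjecture in Chow that we
know of is the one proposed by OpenAI \cite{OpenAI}, with $g=10^{60}$ and
$n=3\binom{10^{60}}3$. We do not use it. The class $\sQQ$, the reduction
of its vanishing to that of $[\sQ]\times[\sQ]$, and the proof that it is
not a $3$-spin relation are due to Kong \cite{Kong}. The propagation of
relations by gluing is used in cohomology in \cite[Theorem~1.7]{CKPPPS}.
Our bound on $N$ rests on D.\,Petersen's computations \cite{Pet15,Pet16},
and the use of local systems to locate relations on $\Mbar_{2,14}$ goes
back to him; see \cite{CKPPPS}. Higher Chow cycles built from units on a
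diagonal originate with A.\,Beilinson \cite{Beilinson}. The comparison
of finite and infinite places follows the pattern of arithmetic
intersection theory \cite{GS}. Up to a constant factor, the fiberwise
integral in \eqref{eq:intro-integral} is the invariant of N.\,Kawazumi
\cite{Kawazumi} and S.-W.\,Zhang \cite{Zhang}, whose positivity is known.
We include a direct proof of the inequality that we need.
\end{unnumberedremark}

\noindent\textbf{1.4. Structure of the paper.}
Section~\ref{sec:input} states the known results that we use.
Section~\ref{sec:boundary} describes the cycles of type $[2^7]$ on the
boundary and bounds $N$. Section~\ref{sec:cross} constructs the
projectors and the tensor $\mathbf t$, and determines the sign of
\eqref{eq:intro-integral}. Section~\ref{sec:product} proves the product
formula. Section~\ref{sec:relation} combines these steps and passes to
other pairs $(g,n)$.

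\medskip\noindent\textbf{Notation and conventions.}
Chow groups have rational coefficients, and intersection theory on
Deligne--Mumford stacks is that of \cite{Vistoli}. We work over $\C$,
except in Section~\ref{sec:product}. Extension of the ground field is
injective on rational Chow groups. Hence an identity between classes
defined over $\Q$, such as tautological classes, holds over $\Q$ if it
holds over $\C$. A correspondence $P$ acts by
$Pa=\pr_{1*}(P\cdot\pr_2^*a)$. The weight filtration is denoted by $W$,
and we use its standard properties \cite{HodgeIII,WeilII}.

\section{Tautological rings and local systems in genus two}
\label{sec:input}

We collect here the facts about genera one and two on which the proof
depends. From Petersen's formulas we then extract the three weight
computations that will be needed.

\subsection{Rational tails and the boundary}

Let $\CC^n$ be the $n$-fold fiber power of the universal curve over
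$\M_2$, and let $\rho:\M^{\rt}_{2,n}\to\CC^n$ contract rational tails.
The fiber of $\M^{\rt}_{2,n}\to\M_2$ at a curve $C$ is the
Fulton--MacPherson space $C[n]$. By \cite{FM}, the ring $H^*(C[n])$ is
generated over $H^*(C^n)$ by boundary divisors. Additively, it is the sum
of $H^*(C^n)$ and Tate twists of groups $H^*(C^m)$ with $m<n$.

Put $Z_n:=\Mbar_{2,n}\setminus\M^{\rt}_{2,n}$. This is the union of the
strata with no vertex of genus two. Let $\nu:\widetilde Z_n\to Z_n$ be the
disjoint union of the gluing maps onto its components. Their sources are
$\Mbar_{1,n+2}$ and products $\Mbar_{1,a+1}\times\Mbar_{1,n-a+1}$. We write
$R^*(Z_n)\subseteq\CH_*(Z_n)$ for the image of the tautological classes on
$\widetilde Z_n$, graded by codimension in $\Mbar_{2,n}$. For $n=14$ we
write $X^{\rt}$, $Z$, and $\widetilde Z$.

\subsection{Known results on tautological rings}

We shall use the following theorems.
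\begin{enumerate}
\item[(K1)] The ring $R^*(\M^{\rt}_{2,n})$ is Gorenstein with socle in
degree $n$ \cite{Tavakol}.
\item[(K2)] The map $R^*(\Mbar_{1,n})\to H^{2*}(\Mbar_{1,n})$ is an
isomorphism for all $n$ \cite{Pet14}.
\item[(K3)] For $n<20$, all even cohomology of $\Mbar_{2,n}$ is
tautological \cite[Theorem~3.8]{Pet16}.
\item[(K4)] For $n\le10$, one has $\CH^*(\M_{1,n})=\Q$, and the pullback
$\CH_*(Y)\to\CH_*(\M_{1,n}\times Y)$ is surjective for every quotient
stack $Y$ of finite type. The cycle class map is an isomorphism onto the
whole cohomology for $\Mbar_{1,n}$ with $n\le10$ and for $\Mbar_{2,n}$
with $n\le9$ \cite{CL}.
\end{enumerate}
Let $R^*(\CC^n)$ be the ring generated by the canonical classes $K_i$ and
the diagonals $\Delta_{ij}$.

\begin{lemma}[Restriction to a fiber]\label{lem:fiber}
The map $R^*(\M^{\rt}_{2,n})\to H^*(C[n])$ is injective, and
$R^*(\CC^n)\to H^*(C^n)^{\Sp_4}$ is an isomorphism. The rings $R^*(\CC^n)$
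are preserved by pullback along diagonals and by the hyperelliptic
involution in any one coordinate.
\end{lemma}
\begin{proof}
By (K1), every nonzero ideal of $R^*(\M^{\rt}_{2,n})$ contains
$\rho^*(K_1\cdots K_n)$. This class is nonzero on $C[n]$, which proves
the first assertion. Since $\rho^*$ is injective, the second map is
injective too. It is surjective by the first fundamental theorem of
invariant theory. Stability under diagonals follows from adjunction.
Finally, $\CH^1(\M_2)=0$, so the graph of the hyperelliptic involution
has class $K_1+K_2-\Delta_{12}$ on $\CC^2$.
\end{proof}

\subsection{Weights in the cohomology of local systems}

For $a\ge b\ge0$, let $\V_{a,b}$ be the irreducible symplectic local system
of highest weight $(a,b)$, with Hodge weight $a+b$. It has no cohomology
on $\M_2$ when $a+b$ is odd, because of the hyperelliptic involution.

\begin{lemma}[Three weight computations]\label{lem:weights}
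Suppose that $a+b\le14$.
\begin{enumerate}
\item[(i)] $H^1(\M_2,\V_{a,b})$ vanishes, except that
$H^1(\M_2,\V_{2,2})=\Q(-3)$.
\item[(ii)] $\Gr^W_{a+b+4}H^3(\M_2,\V_{a,b})$ vanishes unless
$(a,b)=(7,7)$, in which case it has dimension at most one.
\item[(iii)] $W_{17}H^3(\M_2,\V_{7,7})$ has dimension two and Hodge types
$(17,0)$ and $(0,17)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is due to Petersen \cite{Pet16}; see also \cite{Watanabe}. For
the other parts we may assume that $a+b$ is even and positive, since
$\M_2$ is rationally acyclic. By duality we must study the weights
$a+b+2$ and $a+b+3$ in $H^3_c(\M_2,\V_{a,b})$.

The complement of $\M_2$ in $\mathcal A_2$ is $\Sym^2\mathcal A_1$. On
$\mathcal A_1^2$, the system $\V_{a,b}$ is a sum of twists of systems
$\V_j\boxtimes\V_{j'}$, where $\V_j$ is the $j$th symmetric power of the
standard system, $j+j'\le a+b$, and $j,j'\le a$. We have
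$H^0_c(\mathcal A_1,\V_j)=0$. The top weight $j+1$ occurs in
$H^1_c(\mathcal A_1,\V_j)$ only if there are cusp forms of weight $j+2$,
which requires $j\ge10$. Consequently
$H^2_c(\Sym^2\mathcal A_1,\V_{a,b})$ has weights less than $a+b+2$, and
$H^3_c(\Sym^2\mathcal A_1,\V_{7,7})$ has weights less than $17$. By
excision, it suffices to prove the corresponding statements on
$\mathcal A_2$.

By \cite[Theorem~2.1 and Remark~2.2]{Pet15}, the part of weight $a+b+2$ in
$H^3_c(\mathcal A_2,\V_{a,b})$ vanishes unless $a=b$. For odd $a=b$, its
dimension is the number of level one cuspidal eigenforms of weight $2a+4$.
For even $a=b$, it is the number of such eigenforms with vanishing central
$L$-value. There are no cusp forms of weights $6$, $8$, $10$, $14$, and
there is one eigenform of weight $18$. The eigenforms $\Delta$ and
$\Delta E_4$, of weights $12$ and $16$, are positive on the imaginary
axis, so their central values are nonzero. This proves (ii). By the same
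theorem, the part of weight $17$ in $H^3_c(\mathcal A_2,\V_{7,7})$ is the
two-dimensional contribution of Igusa's cusp form of weight ten, which is
a Saito--Kurokawa lift. Its Hodge types are $(17,0)$ and $(0,17)$, which
proves (iii).
\end{proof}

Let $\mathbb H^j$ be the local system on $\M_2$ with fiber $H^j(C[14])$.
It is a sum of twists of systems $\V_{a,b}$ with $a+b\le14$ and
$a+b\equiv j\pmod2$. The system $\V_{7,7}$ occurs only inside
$H^1(C)^{\otimes14}\subseteq H^{14}(C[14])$. By Weyl's construction and
the sign rule, its multiplicity space is the representation
$[7,7]\otimes\operatorname{sgn}=[2^7]$.

The Leray spectral sequence of $X^{\rt}\to\M_2$ degenerates, and the
coarse space of $\M_2$ is affine of dimension three. We thus have exact
sequences of mixed Hodge structures
\begin{equation}\label{eq:leray}
0\to H^3(\M_2,\mathbb H^{2k-4})\to H^{2k-1}(X^{\rt})
\to H^1(\M_2,\mathbb H^{2k-2})\to0.
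\end{equation}
By Lemma~\ref{lem:weights}(i), the last term is pure of weight $2k$.

\section{Boundary cycles and multiplicity one}
\label{sec:boundary}

The Chow groups of $Z$ contain nontautological classes, coming from
elliptic components with at least eleven special points. We first show
that $\eps$ removes them, even after taking the product with another
space. We then bound $N$ by means of \eqref{eq:leray}.

\subsection{Alternating classes in genus one}

Index the markings of $\M_{1,m+1}$ by $0,1,\ldots,m$. For
$J\subseteq\{1,\ldots,m\}$, let $f_J$ be the map to $\M_{1,J\cup\{0\}}$
which forgets the other markings.

\begin{lemma}[Reduction to alternating classes]\label{lem:alternating}
Let $Y$ be a quotient Deligne--Mumford stack of finite type. Every class in
$\CH_*(\M_{1,m+1}\times Y)$ is a sum of classes $f_J^*\gamma_J$, where
$\gamma_J\in\CH_*(\M_{1,J\cup\{0\}}\times Y)$ is alternating under $\SG_J$.
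\end{lemma}
\begin{proof}
We use induction on $m$, the cases $m\le1$ being trivial. A representation
of $\SG_m$ is spanned by its alternating vectors and by the vectors fixed
by some transposition. It therefore suffices to treat a class $\gamma$
fixed by a transposition $(a\,b)$.

Take the marking $0$ as origin. Then $\M_{1,m+1}$ is open in the fiber
power $\EE^m$ of the universal elliptic curve. Extend $\gamma$ to an
invariant class on $\EE^m\times Y$. The extension is a pullback from
$\Sym^2\EE\times_{\M_{1,1}}\EE^{m-2}\times Y$. The sum map
$\Sym^2\EE\to\EE$ is a $\mathbb P^1$-bundle, and the divisors containing
the origin form a section. The preimage of this section is disjoint from
$\M_{1,m+1}$. By the projective bundle formula, $\gamma=s^*\gamma'$ for
some $\gamma'\in\CH_*(\EE^{m-1}\times Y)$, where $s$ replaces the pair
$(p_a,p_b)$ by $p_a+p_b$.

On the universal curve over $\M_{1,3}$, Abel's theorem and
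$\CH^1(\M_{1,3})=0$ give the identity of divisor classes
\[
[p_a+p_b]=[p_a]+[p_b]-[0],
\]
where each bracket denotes a section. Pullback along a section is
intersection with that section followed by pushforward. Hence
$\gamma=s_a^*\gamma'+s_b^*\gamma'-s_0^*\gamma'$, where $s_a$, $s_b$, $s_0$
replace the pair by $p_a$, $p_b$, $0$. Each of these three maps factors
through a forgetful map to $\M_{1,m}$, and the induction hypothesis
applies.
\end{proof}

\subsection{The isotypic part of the boundary}

\begin{proposition}[Generation by strata]\label{prop:strata}
For $Y$ as in Lemma~\ref{lem:alternating}, the space
$\eps\CH_*(Z\times Y)$ is spanned by products $\eps[B]\times\beta$, where
$B\subseteq Z$ is the closure of a stratum and $\beta\in\CH_*(Y)$. In
particular, $\eps\CH_*(Z)\subseteq R^*(Z)$.
\end{proposition}
\begin{proof}
Filter $Z$ by the number of edges of the dual graph. This filtration is
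$\SG_{14}$-stable, so by excision we may work on the union of the open
strata with a given number of edges. Fix one of them, with graph $\Gamma$.
It is a finite quotient of $\M_\Gamma=\prod_v\M_{g_v,n_v}$, where all
$g_v\le1$. We show that every class on $\M_\Gamma\times Y$ is the sum of a
pullback from $Y$ and of classes whose pushforwards are killed by $\eps$.

The rational factors of $\M_\Gamma$ are open in affine spaces. Every class
is therefore a pullback from the product of $Y$ and the elliptic factors.
In particular, it is fixed by the transposition of two legs at a rational
vertex.

Let $v$ be a vertex of genus one. Its half-edges are legs, or lead to
rational tails, or are of neither kind. Let $t$ be the number of those
leading to rational tails. Since $\Gamma$ has genus two, there are one or
two half-edges of the third kind. Take one of them as the marking $0$, and
apply Lemma~\ref{lem:alternating} at $v$, absorbing the other elliptic
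factor, if any, into $Y$. By (K4), a term with $|J|\le9$ is a pullback from
the remaining factors.

Consider a term with $|J|\ge10$, and let $J_0\subseteq J$ consist of the
legs. Then $|J_0|+t\ge9$. Each of the $t$ tails has a vertex with at least
two legs. The term is thus alternating under $\SG_{J_0}$ and fixed by $t$
disjoint transpositions which move no element of $J_0$. By Pieri's rule,
the invariants of these transpositions in $[2^7]$ form the representation
$[2^{7-t}]$ of the remaining labels. It contains a vector alternating under
$\SG_{J_0}$ only if $|J_0|\le7-t$. Hence $\eps$ kills the pushforward of
the term.

If $\Gamma$ has a second vertex of genus one, repeat the argument there.
\end{proof}

\begin{corollary}\label{cor:odd}
Restriction gives isomorphisms
\[
\eps H^{2k-1}(X)\cong\eps\,W_{2k-1}H^3(\M_2,\mathbb H^{2k-4}).
\]
\end{corollary}
\begin{proof}
The map $H^{2k-1}(X)\to H^{2k-1}(X^{\rt})$ has image $W_{2k-1}$, and its
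kernel is the image of the Gysin map $\nu_*$ from $\widetilde Z$. Apply
Proposition~\ref{prop:strata}, with $Y=\widetilde Z$, to the graph of $\nu$.
It shows that $\eps\nu_*$ is induced by a sum of exterior products of
algebraic cycles. Hence $\eps\nu_*$ kills odd classes. The description of
the image follows from \eqref{eq:leray}.
\end{proof}

\subsection{Homologically trivial classes}

\begin{lemma}[Tautological classes on the boundary]\label{lem:descent}
For $n\le14$, the cycle class map
$R^k(Z_n)\to W_{2k}H^{2k}_{Z_n}(\Mbar_{2,n})$ is an isomorphism.
\end{lemma}
\begin{proof}
By \cite[Appendix~A]{GP}, the fiber product
$\widetilde Z_n\times_{Z_n}\widetilde Z_n$ is covered by a disjoint union
$Z'$ of products $\prod_v\Mbar_{g_v,n_v}$, with both projections
$q_1,q_2:Z'\to\widetilde Z_n$ given by gluing maps. Cohomological descent
gives exact sequences
\[
H_j(Z')\xrightarrow{\ q_{1*}-q_{2*}\ }H_j(\widetilde Z_n)
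\longrightarrow W_{-j}H_j(Z_n)\longrightarrow0 .
\]
In each component of $Z'$ or $\widetilde Z_n$, all factors have genus at
most one. Two factors of genus one have at most $n+2\le16$ markings
together, so by (K4) at most one factor has odd cohomology. By (K2) and
Keel's theorem in genus zero \cite{Keel}, the tautological classes on
$Z'$ and on $\widetilde Z_n$ map isomorphically onto the even homology.
This proves surjectivity.

If a tautological class on $\widetilde Z_n$ vanishes in $H_*(Z_n)$, it
equals $q_{1*}\gamma-q_{2*}\gamma$ in homology for some tautological
$\gamma$. The same equality then holds in Chow, so the class vanishes in
$\CH_*(Z_n)$.
\end{proof}

Let $\delta:H^{2k-1}(X^{\rt})\to H^{2k}_Z(X)$ be the connecting map. It
kills $W_{2k-1}$. Using Lemma~\ref{lem:descent}, we obtain equivariant maps
\begin{equation}\label{eq:phi}
\phi:\Gr^W_{2k}H^{2k-1}(X^{\rt})\xrightarrow{\ \delta\ }R^k(Z)
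\longrightarrow R^k(X).
\end{equation}

\begin{proposition}[Multiplicity at most one]\label{prop:multiplicity}
Either $N=0$, or $N$ is a single copy of $[2^7]$ in codimension $9$.
\end{proposition}
\begin{proof}
Let $\alpha\in N$ be homogeneous. By Lemma~\ref{lem:fiber}, it vanishes in
$\CH^*(X^{\rt})$. By Proposition~\ref{prop:strata}, it is the image of an
element of $R^*(Z)$. The class of this element in $H^*_Z(X)$ dies in
$H^*(X)$, so it lies in the image of $\delta$. By strictness of the weight
filtration, $\alpha$ lies in the image of $\phi$.

Consider the classes
\begin{equation}\label{eq:old}
\tau\cdot f^*c,\qquad \tau\in R^{k-3}(X),\qquad
c\in W_6H^5(\M^{\rt}_{2,4}),
\end{equation}
where $f:X\to\Mbar_{2,4}$ is any forgetful map. We claim that their images
span the last term of \eqref{eq:leray}. By Lemma~\ref{lem:weights}(i), only
the $\V_{2,2}$-isotypic part of $\mathbb H^*$ contributes to that term. By
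the first fundamental theorem, the $\V_{2,2}$-isotypic part of a tensor
power of $H^1(C)$ is spanned by tensors obtained from that of
$H^1(C)^{\otimes4}$ by inserting symplectic forms. Also, $H^*(C[14])$ is
generated over $H^*(C^{14})$ by tautological divisors. So its
$\V_{2,2}$-isotypic part is spanned by products of tautological classes
with pullbacks from the $\V_{2,2}$-isotypic part of $H^4(C[4])$. The
group $H^1(\M_2,H^4(C[4]))$ is pure of weight six, so each of its elements
lifts to a class $c$ as in \eqref{eq:old}. This proves the claim.

Next, $\phi$ kills the classes \eqref{eq:old}. Indeed, by
Lemma~\ref{lem:descent}, $\delta c$ is the class of some
$\gamma\in R^3(Z_4)$. The image of $\gamma$ in $\CH^3(\Mbar_{2,4})$ is
homologically trivial, hence zero by (K4). Since $f^{-1}(Z_4)=Z$, the class
$\delta(\tau\cdot f^*c)$ is represented by $\tau\cap f^*\gamma\in R^k(Z)$,
whose image in $R^k(X)$ is zero.

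Thus $N$ is a subquotient of
$\bigoplus_k\Gr^W_{2k}H^3(\M_2,\mathbb H^{2k-4})$. By
Lemma~\ref{lem:weights}(ii), only $\V_{7,7}$ contributes to this sum. It
contributes at most one copy of $[2^7]$, for $k=9$.
\end{proof}

\section{The holomorphic form and the cross-ratio}
\label{sec:cross}

We construct two correspondences on $X$. The first is relative over
$\Mbar_2$ and carries the function $u$. The second cuts out a Hodge
structure of rank two and will be used to test the resulting relation.

\subsection{The two projectors}

By Lemma~\ref{lem:fiber}, there is a unique class
$P^\circ\in R^{14}(\CC^{14}\times_{\M_2}\CC^{14})$ which acts on
$H^*(C^{14})$ as the projector onto the $\V_{7,7}$-isotypic part. By
uniqueness, it is invariant under transposition of the two factors and
under the diagonal action of $\SG_{14}$. Extend $(\rho\times\rho)^*P^\circ$
to a class
\[
P\in\CH_{17}(X\times_{\Mbar_2}X)
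\]
defined over $\Q$, and average so that $P$ has the same symmetries. We also
write $P$ for its image in $\CH^{17}(X\times X)$.

Let $e\in\Q[\SG_{14}]$ be the average over the group generated by
$(1\,2),(3\,4),\ldots,(13\,14)$. Its image on $[2^7]$ has dimension one. By
(K3), the projector of $H^*(X)$ onto its odd part is induced by a cycle
$\pi_{\mathrm{odd}}$ defined over $\Q$, namely the diagonal minus a sum of
products of tautological classes. Put
\[
\Pi:=e\circ\eps\circ P\circ\pi_{\mathrm{odd}}\in\CH^{17}(X\times X).
\]

\begin{proposition}[The Hodge structure of rank two]\label{prop:S}
On $H^*(X)$, the correspondence $\Pi$ is the orthogonal projector onto a
subspace $S\subseteq H^{17}(X)$ such that
$S_\C=\C\omega\oplus\C\overline\omega$, where $\omega$ is a nonzero
holomorphic $17$-form. Moreover, $P\omega=\eps\omega=e\omega=\omega$.
\end{proposition}
\begin{proof}
Since $P$ is relative over $\Mbar_2$, its action commutes with restriction
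to $X^{\rt}$. On $H^3(\M_2,\mathbb H^*)$ it acts through its action on the
fibers. By Corollary~\ref{cor:odd}, it therefore acts on
$\eps H^{\mathrm{odd}}(X)$ as an idempotent with image
$W_{17}H^3(\M_2,\V_{7,7})\otimes[2^7]$. The four factors of $\Pi$ commute
on cohomology and are self-adjoint. The assertion now follows from
Lemma~\ref{lem:weights}(iii).
\end{proof}

The class of $\Pi$ lies in $S\otimes S$ and has type $(17,17)$. It is thus
represented by a closed form
\[
\Omega=c_1\,\pr_1^*\omega\wedge\pr_2^*\overline\omega
+c_2\,\pr_1^*\overline\omega\wedge\pr_2^*\omega,\qquad c_1,c_2\in\C.
\]
Let $dv$ be the probability measure on $X(\C)$ proportional to
$\omega\wedge\overline\omega$. The Lefschetz number of $\Pi$ is $-2$, so the
restriction of $\Omega$ to the diagonal is $-2\,dv$. We shall also use the
following consequence of the fact that $\omega$ has top degree.
\begin{equation}\label{eq:dominant}
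\text{$\Omega$ vanishes on every subvariety not dominating both factors.}
\end{equation}

For a nonzero rational function $h$ on $X$ and a $17$-dimensional cycle
$P'$ on $X\times X$, define
\[
I(h,P'):=\int_{P'}\log|h\circ\pr_1|\;\Omega,
\]
where only the components dominating both factors are counted. The action
of $P'$ on $\omega$ is given by the trace along these components. Hence
\begin{equation}\label{eq:I}
I(h,P')=\int_X\log|h|\,
\bigl(c_1\,\omega\wedge\overline{P'\omega}
+c_2\,\overline\omega\wedge P'\omega\bigr).
\end{equation}
In particular, $I(h,P')$ depends only on the class of $P'$, and
\begin{equation}\label{eq:IP}
I(u,P)=-2\int_X\log|u|\,dv.
\end{equation}

\subsection{The tensor attached to the cross-ratio}

Let $U\subseteq\M_{2,14}$ be the open locus where no two markings are
hyperelliptic conjugates, and put $D:=X\setminus U$. Then $U$ is
$\SG_{14}$-stable, $D$ contains $Z$, and the cross-ratio \eqref{eq:u} is a
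unit on $U$. Intersection with the Cartier divisor $\pr_1^*\dv(u)$ defines
a class
\begin{equation}\label{eq:z}
z:=(\eps\times\eps)_*\bigl(\pr_1^*\dv(u)\cdot P\bigr)\in\CH_{16}(D\times X).
\end{equation}

\begin{proposition}[Decomposition of the divisor]\label{prop:tensor}
There are homogeneous classes $\alpha_i\in\CH_*(D)$ and
$\beta_i\in\eps R^*(X)$, defined over $\Q$, such that
\[
z=\sum_i\alpha_i\times\beta_i,
\]
the $\beta_i$ are linearly independent, and the image $\overline\alpha_i$
of each $\alpha_i$ in $\CH^*(X)$ lies in $\eps R^*(X)$. The tensor
\[
\mathbf t:=\sum_i\overline\alpha_i\otimes\beta_i
\in\eps R^*(X)\otimes\eps R^*(X)
\]
maps to zero in $\CH^*(X\times X)$.
\end{proposition}
\begin{proof}
We can view $U$ as an open subset of $\CC^{14}$. Its complement $D^\circ$ is
the union of the divisors $\{p_j=p_i\}$ and $\{p_j=\overline p_i\}$, where
the bar denotes hyperelliptic conjugation. Each is the image of an
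embedding $d:\CC^{13}\to\CC^{14}$. By Lemma~\ref{lem:fiber}, the class
$(d\times1)^*P^\circ$ lies in $R^*(\CC^{27})$. On a fiber it induces an
$\Sp_4$-equivariant map $H^*(C^{14})\to H^*(C^{13})$ which factors through
the $\V_{7,7}$-isotypic part. This map is zero, because $\V_{7,7}$ does not
occur in $H^*(C^{13})$. By Lemma~\ref{lem:fiber} again,
$(d\times1)^*P^\circ=0$ in Chow. Hence
\[
\pr_1^*\dv(u)\cdot P^\circ=0\quad\text{in }\CH_{16}(D^\circ\times_{\M_2}\CC^{14}).
\]

Apply the refined pullback along $\rho\times\rho$. It follows that the
class $\pr_1^*\dv(u)\cdot P$ in $\CH_{16}(D\times_{\Mbar_2}X)$ restricts to
zero over $\M_2$. It therefore comes from $Z\times_{\Mbar_2}Z$, and $z$
comes from $(\eps\times\eps)_*\CH_{16}(Z\times Z)$. Apply
Proposition~\ref{prop:strata} to the first factor with $Y=Z$, and then to
the second with $Y$ a point. We find that $z$ is a combination of products
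$\eps[B]\times\eps[B']$ of strata classes. Expanding the second factors in
a homogeneous basis of $\eps R^*(X)$ gives the stated expression.

Finally, $z$ maps to zero in $\CH^*(X\times X)$ because $\dv(u)$ is principal.
\end{proof}

\subsection{Positivity of the logarithmic integral}

\begin{proposition}[Positivity]\label{prop:positive}
One has $\int_X\log|u|\,dv>0$.
\end{proposition}
\begin{proof}
The function $\log|u|$ is integrable against smooth forms, so we may
integrate first along the fibers of $\CC^{14}\to\M_2$. Since $\rho$ is
proper and birational, $\omega$ defines a holomorphic form on $\CC^{14}$.
Along the fiber $C^{14}$, it is the product of a volume element of the base
and an element of $H^0(C,K_C)^{\otimes14}$.

Let $\omega_1,\omega_2$ be an orthonormal basis of $H^0(C,K_C)$. The
holomorphic two-forms on $C^2$ which are invariant under exchanging the
factors are the multiples of
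\[
\theta=\omega_1(p)\wedge\omega_2(q)-\omega_2(p)\wedge\omega_1(q).
\]
Since $e\omega=\omega$, the element of $H^0(C,K_C)^{\otimes14}$ above is a
multiple of $\theta(p_1,p_2)\wedge\cdots\wedge\theta(p_{13},p_{14})$. The
conditional measure of $dv$ on the fiber is therefore $\mu^{\otimes7}$,
where $\mu$ is the probability measure on $C^2$ proportional to
$\theta\wedge\overline\theta$.

Put $m_{ab}=\frac i2\omega_a\wedge\overline\omega_b$, so that
$\int_Cm_{ab}=\delta_{ab}$. Define real measures by
\[
\sigma_0=\tfrac12(m_{11}+m_{22}),\qquad
\sigma_1+i\sigma_2=m_{12},\qquad
\sigma_3=\tfrac12(m_{11}-m_{22}).
\]
Then
\begin{align*}
\mu&=\tfrac12\bigl(m_{11}\otimes m_{22}+m_{22}\otimes m_{11}
-m_{12}\otimes m_{21}-m_{21}\otimes m_{12}\bigr)\\
&=\sigma_0\otimes\sigma_0-\sum_{k=1}^3\sigma_k\otimes\sigma_k .
\end{align*}
The measure $\sigma_0$ has mass one, and the other three have mass zero.
Thus both marginals of $\mu$ equal $\sigma_0$. The pairs $(p_1,p_2)$ and
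$(p_3,p_4)$ have law $\mu$, whereas $(p_1,p_3)$ and $(p_2,p_4)$ have law
$\sigma_0\otimes\sigma_0$. Fix an affine coordinate $x$ on the canonical
image of $C$. From \eqref{eq:u} we get
\begin{align*}
\int_{C^{14}}\log|u|\,d\mu^{\otimes7}
&=2\int_{C^2}\log|x(p)-x(q)|\,d(\mu-\sigma_0\otimes\sigma_0)\\
&=2\sum_{k=1}^3\iint_{\C^2}\log\frac1{|x-y|}\,
d(x_*\sigma_k)(x)\,d(x_*\sigma_k)(y).
\end{align*}
For $k=1,2,3$, the measure $\sigma_k$ is nonzero and invariant under the
hyperelliptic involution. Hence $x_*\sigma_k$ is a nonzero signed measure
of mass zero on $\mathbb P^1$. Its density lies in $L^{3/2}$, because the
canonical map has only simple branch points. The corresponding double
integral is therefore the Dirichlet integral of its logarithmic potential,
divided by $2\pi$, and is strictly positive.
\end{proof}

\section{The regulator and the product formula}
\label{sec:product}

We now show that a relation with trivial tensor would force an integral
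such as \eqref{eq:IP} to vanish. The argument uses the reduction of $X$
modulo every prime. In this section $X$, $U$, and $D$ are taken over $\Q$.

Let $\mathscr X$ be the stack $\Mbar_{2,14}$ over $\Z$. It is smooth and
proper. Let $j:\mathscr U\hookrightarrow\mathscr X$ be the locus of smooth
curves whose markings have pairwise distinct canonical images. In every
characteristic, the canonical map is a double cover of a projective line,
and its fibers are the orbits of the hyperelliptic involution. Thus
$\mathscr U$ has generic fiber $U$. The function $u$ and its
$\SG_{14}$-translates are units on $\mathscr U$, being cross-ratios of
disjoint sections of a $\mathbb P^1$-bundle.

\subsection{Compact supports in every characteristic}

Fix primes $p\ne\ell$. Let $K$ be the maximal unramified extension of
$\Q_p$ and $O$ its ring of integers. Cohomology in this subsection has
coefficients in $\Q_\ell$. Proper and smooth base change, valid for these
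stacks \cite{BE}, give
\[
H^*(\mathscr X_O)\cong H^*(\mathscr X_{\Fbar})\cong H^*(X_{\overline K}).
\]
Let $S_\ell\subseteq H^{17}(\mathscr X_O)$ be the image of $\Pi$. It is
stable under Frobenius and pure of weight $17$.

\begin{lemma}[Lifting to compact supports]\label{lem:compact}
The space $S_\ell$ lies in the image of
$H^{17}(\mathscr X_O,j_!\Q_\ell)=H^{17}_c(\mathscr U_{\Fbar})$.
\end{lemma}
\begin{proof}
We must show that $S_\ell$ restricts to zero on
$(\mathscr X\setminus\mathscr U)_{\Fbar}$. We use two facts.
\begin{enumerate}
\item[(a)] In characteristic zero, $S$ pulls back to zero on every smooth
proper variety or stack of dimension at most $16$. This follows from its
Hodge types.
\item[(b)] If $T'\to T$ is a surjection of proper Deligne--Mumford stacks
over a finite field, then the kernel of $H^{17}(T_{\Fbar})\to H^{17}(T'_{\Fbar})$
has weights at most $16$. This follows from cohomological descent and
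\cite{WeilII}.
\end{enumerate}
By (b), it suffices to show that $S_\ell$ pulls back to zero on each member
of a finite family of proper stacks covering
$(\mathscr X\setminus\mathscr U)_{\Fbar}$.

The sources of the gluing maps onto the components of
$\mathscr X\setminus\M_{2,14}$ are smooth and proper over $\Z$, of relative
dimension $16$. By (a) and base change, $S_\ell$ vanishes on them. By (b),
it vanishes on the whole boundary, and so comes from
$H^{17}_c((\M_{2,14})_{\Fbar})$.

Let $\overline\CC^{\,n}$ be the $n$-fold fiber power of the universal curve
over $\Mbar_2$, defined over $\Z$. The stabilization map
$\rho:\mathscr X\to\overline\CC^{\,14}$ is proper and surjective, and it is
an isomorphism over the open subset $\M_{2,14}$. Hence every $s\in S_\ell$
has the form $\rho^*s'$ with
\[
s'\in H^{17}(\overline\CC^{\,14}_{\Fbar})=H^{17}(\overline\CC^{\,14}_O).
\]
The hyperelliptic involution extends to all stable curves of genus two
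over $\Z$, since $\Mbar_2$ is normal and its inertia is finite and
unramified. For $a\ne b$, consider the composite
\[
f:\Mbar_{2,13}\longrightarrow\overline\CC^{\,13}
\cong\{p_b=\overline p_a\}\subseteq\overline\CC^{\,14}.
\]
In characteristic zero, choose a smooth projective variety of dimension
$16$ which surjects onto $\Mbar_{2,13}$ and on which $f$ lifts to $X$. By
(a), $s$ vanishes on this variety, so $f^*s'$ vanishes on the geometric
generic fiber of $\Mbar_{2,13}$. This stack is smooth and proper over $\Z$,
so $f^*s'$ also vanishes on its special fiber. Therefore $s$ vanishes on
the special fiber of
$\Mbar_{2,13}\times_{\overline\CC^{\,14}}\mathscr X$. These fiber products,
for all $a\ne b$, together with the boundary, cover
$\mathscr X\setminus\mathscr U$.
\end{proof}

\subsection{The product formula}

For a smooth variety $T$ over $\Q$, a class in the higher Chow group
$\CH^k(T,1)$ is represented by a finite sum $\sum_t(T_t,h_t)$. Here $T_t$ is
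a subvariety of codimension $k-1$, $h_t\in\Q(T_t)^\times\otimes\Q$, and
$\sum_t\dv h_t=0$. Such sums are taken modulo tame symbols. We use the
localization sequence \cite{Bloch94}. We also use the real and $\ell$-adic
regulators, and their compatibility with products, pullback, and proper
pushforward \cite{Bloch86,Jannsen,GL}.

\begin{proposition}[Product formula]\label{prop:product}
Let $u_a$ be finitely many units on $\mathscr U$, and let
$P_a\in\CH^{17}(X\times X)$. Suppose that
\begin{equation}\label{eq:hypothesis}
\sum_a\pr_1^*\dv(u_a)\cdot P_a=\sum_i\alpha_i\times\beta_i
\quad\text{in }\CH_{16}(D\times X),
\end{equation}
where $\alpha_i\in\CH_*(D)$ and $\beta_i\in\CH_*(X)$ are homogeneous, with
$\dim\alpha_i+\dim\beta_i=16$. If every $\alpha_i$ maps to zero in
$\CH_*(X)$, then
\[
\sum_aI(u_a,P_a)=0.
\]
\end{proposition}
\begin{proof}
Choose a smooth projective variety $Y$ over $\Q$ and a generically finite
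surjection $\varpi:Y\to X$, of degree $d_Y$. Let $U_Y$ and $D_Y$ be the
preimages of $U$ and $D$. We pull back all functions, forms, and classes to
$Y$ without changing notation, using the refined pullback for classes
supported on $D$. Then \eqref{eq:hypothesis} holds in $\CH_{16}(D_Y\times Y)$,
and each $\alpha_i$ maps to zero in $\CH_*(Y)$.

\smallskip\noindent\emph{The higher cycle.}
Let $\partial$ denote the boundary maps of the localization sequences.
Choose $\zeta_i\in\CH^*(U_Y,1)$ with $\partial\zeta_i=\alpha_i$, and set
\begin{equation}\label{eq:eta}
\eta^\circ:=\sum_a\pr_1^*\{u_a\}\cdot P_a-\sum_i\zeta_i\times\beta_i
\in\CH^{18}(U_Y\times Y,1).
\end{equation}
By \eqref{eq:hypothesis}, $\partial\eta^\circ=0$. So $\eta^\circ$ is the
restriction of some $\eta\in\CH^{18}(Y\times Y,1)$. Let
\[
r\in\CH^1(\operatorname{Spec}\Q,1)=\Q^\times\otimes\Q
\]
be the pushforward of $\eta\cdot\Pi\in\CH^{35}(Y\times Y,1)$.

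\smallskip\noindent\emph{The infinite place.}
For a sum $\sum_t(T_t,h_t)$ with $17$-dimensional $T_t\subseteq Y\times Y$,
put
\[
\reg\sum_t(T_t,h_t):=\sum_t\int_{T_t(\C)}\log|h_t|\;\Omega .
\]
This is the pairing of the real regulator with the closed $(17,17)$-form
$\Omega$, and it vanishes on tame symbols. Since $\Omega$ represents $\Pi$,
compatibility with products and pushforward gives $\log|r|=\pm\reg\eta$.

By \eqref{eq:dominant}, components contained in $D_Y\times Y$ do not
contribute to $\reg$. Thus $\reg\eta$ can be computed from any
representative of $\eta^\circ$. The terms $\zeta_i\times\beta_i$ do not
contribute either, because $\dim\beta_i\le16$. The pullback of $P_a$ acts
on $\varpi^*\omega$ as $d_Y\varpi^*P_a\omega$. Using \eqref{eq:I} on $Y$,
we obtain
\begin{equation}\label{eq:arch}
\log|r|=\pm d_Y^2\sum_aI(u_a,P_a).
\end{equation}

\smallskip\noindent\emph{The finite places.}
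Fix $p$, and let $\ell$, $K$, and $O$ be as above. The valuation $v_p(r)$
is the Kummer class $\kappa(r)\in H^1(K,\Q_\ell(1))=\Q_\ell$. With $\int$
denoting pushforward to the cohomology of $\operatorname{Spec}K$,
\[
\kappa(r)=\int_{(Y\times Y)_K}\cl(\eta)\cup\cl(\Pi).
\]
The Hochschild--Serre spectral sequence and the Kummer class of $p$ give a
Frobenius-equivariant splitting
\[
H^{2k}(X_K,\Q_\ell(k))=H^{2k}(\mathscr X_O,\Q_\ell(k))
\oplus H^{2k-1}(\mathscr X_O,\Q_\ell(k-1)),
\]
and likewise for $X\times X$. The second summand has weight one. The class
of a cycle defined over $\Q$ is fixed by Frobenius, so it lies in the first
summand. Thus the classes of $\beta_i$, $P_a$, and $\Pi$ all extend over
$O$. In particular, $\cl(\Pi)$ is a sum of products $s\times s'$ with
$s,s'\in S_\ell$. From now on we omit Tate twists.

Fix such a product. By Lemma~\ref{lem:compact}, lift $s$ to
$\widetilde s\in H^{17}(\mathscr X_O,j_!\Q_\ell)$. The projection formula
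gives
\[
\int_{(Y\times Y)_K}\cl(\eta)\cup(s\times s')
=\pm\int_{(U_Y)_K}\widetilde s\cup\vartheta,\qquad
\vartheta:=\pr_{1*}\bigl(\cl(\eta^\circ)\cup\pr_2^*s'\bigr).
\]
By \eqref{eq:eta}, in $H^{18}((U_Y)_K)$ we have
\[
\vartheta=d_Y\sum_a\kappa(u_a)\cup P_as'
-d_Y\sum_i\cl(\zeta_i)\cup\int_{X_K}\cl(\beta_i)\cup s'.
\]
Each integral in the second sum is the image of a class of odd degree on
$\operatorname{Spec}O$. It vanishes because $O$ is strictly henselian. The
first sum is the pullback of a class in $H^{18}(\mathscr U_O)$, because each
$u_a$ is a unit on $\mathscr U$. Consequently $\widetilde s\cup\vartheta$ is
the pullback of a class in
\[
H^{35}(\mathscr X_O,j_!\Q_\ell)=H^{35}_c(\mathscr U_{\Fbar}).
\]
This group is zero, since $\dim\mathscr U_{\Fbar}=17$.

We conclude that $v_p(r)=0$ for every $p$. Hence $\log|r|=0$, and
\eqref{eq:arch} completes the proof.
\end{proof}

\section{The relation and its propagation}
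\label{sec:relation}

We combine the product formula with the positivity of
Section~\ref{sec:cross} to show that $\mathbf t$ is nonzero. The vanishing
of the exterior square then follows from irreducibility, and gluing carries
the result to higher genus.

\subsection{Vanishing of the exterior square}

\begin{proposition}[Nontriviality of the tensor]\label{prop:nonzero}
The tensor $\mathbf t$ of Proposition~\ref{prop:tensor} is nonzero.
\end{proposition}
\begin{proof}
Suppose that $\mathbf t=0$. Since the $\beta_i$ are independent, every
$\overline\alpha_i$ vanishes. Write $\eps=\sum_\sigma\eps_\sigma\sigma$, and
for $\sigma,\tau\in\SG_{14}$ put
\[
u_{\sigma,\tau}=u\circ\sigma^{-1},\qquad
P_{\sigma,\tau}=\eps_\sigma\eps_\tau(\sigma\times\tau)_*P.
\]
By \eqref{eq:z} and Proposition~\ref{prop:tensor}, these data satisfy the
hypotheses of Proposition~\ref{prop:product}. Since $\eps\omega=\omega$, a
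change of variables gives
\[
0=\sum_{\sigma,\tau}I(u_{\sigma,\tau},P_{\sigma,\tau})
=\int_P\log|u\circ\pr_1|\,(\eps\times\eps)^*\Omega=I(u,P).
\]
But $I(u,P)<0$ by \eqref{eq:IP} and Proposition~\ref{prop:positive}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:square}]
Let $\mathcal K$ be the kernel of the exterior product on
$\eps R^*(X)\otimes\eps R^*(X)$. Take $\sum_ia_i\otimes b_i\in\mathcal K$,
with the $a_i$ linearly independent. For $\gamma\in R^*(X)$, multiply
$\sum_ia_i\times b_i$ by $\pr_2^*\gamma$ and push forward along $\pr_1$.
This gives $\sum_i\deg(b_i\gamma)\,a_i=0$, so that $\deg(b_i\gamma)=0$ for
all $i$. By (K3) and Poincar\'e duality, each $b_i$ lies in $N$. The same
argument applies to the first factor, and therefore
$\mathcal K\subseteq N\otimes N$.

By Propositions~\ref{prop:tensor} and~\ref{prop:nonzero}, $\mathcal K\ne0$.
Hence $N\ne0$, and Proposition~\ref{prop:multiplicity} identifies $N$ with
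$[2^7]$. This representation is absolutely irreducible, so $N\otimes N$ is
irreducible under $\SG_{14}\times\SG_{14}$. Since $\mathcal K$ is a nonzero
subrepresentation, $\mathcal K=N\otimes N$. Finally, $[\sQ]\in N$ by
\eqref{eq:Q}.
\end{proof}

\begin{remark}[The vanishing is not caused by that of a factor]
The class $[\sQ]$ itself is nonzero, as expected in
\cite[Question~1.5]{CKPPPS}, where unverified arguments for this are also
reported. Indeed, $N\ne0$, so the proof of
Proposition~\ref{prop:multiplicity} shows that the kernel of \eqref{eq:phi}
for $k=9$ is spanned by the classes \eqref{eq:old}. In these classes $\tau$
has degree six, so they vanish on $\M_{2,14}$ by \cite{Ionel}. The strata
defining $\sQ$ lie in $Z$. If $[\sQ]$ were zero, $\sQ$ would therefore
vanish in the homology of $X\setminus\M_{2,14}$. This contradicts the
nonvanishing proved in \cite{CKPPPS} as the second step of the proof of
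Theorem~1.3 there. We do not use this remark.
\end{remark}

\subsection{Incompleteness in genus four and beyond}

The $3$-spin relations are preserved by forgetful pushforward and by
pullback along gluing maps \cite[Section~5.3]{Pix13}. Here the relations on
a product of moduli spaces are, by definition, generated by the $3$-spin
relations of the factors. The ideals $\ChowRel$ are preserved by forgetful
pullback and by gluing with arbitrary tautological classes.

\begin{proof}[Proof of Theorem~\ref{intro:pixton}]
By \eqref{eq:QQ} and Theorem~\ref{intro:square},
\[
[\sQQ]=\xi_*(1\times\pi)^*\bigl([\sQ]\times[\sQ]\bigr)=0.
\]
That $\sQQ\notin\Spin_{4,27}$ is \cite[Proposition~1]{Kong}. It follows from
\eqref{eq:Q} and the identity $(1\otimes\pi_*)\xi^*\sQQ=-16\,\sQ\otimes\sQ$.
It remains to propagate the relation.

\smallskip\noindent\emph{Adding markings.}
Let $\alpha\in\ChowRel_{g,n}\setminus\Spin_{g,n}$, and let $\pi$ forget a
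new marking. Then $\pi^*\alpha\in\ChowRel_{g,n+1}$. It is not a $3$-spin
relation, since $\pi_*(\psi_{n+1}\pi^*\alpha)=(2g-2+n)\alpha$. It therefore
suffices to treat the pairs $(g,27)$ with $g>4$ and $(g,0)$ with $g\ge490$.

\smallskip\noindent\emph{Adding a marked tail.}
For $h\ge1$, let $\xi:\Mbar_{4,27}\times\Mbar_{h,2}\to\Mbar_{4+h,27}$ be a
gluing map. Both sides of the node carry markings, so a stable graph has at
most one edge of this type. The excess intersection formula
\cite[Appendix~A]{GP} gives
\[
\xi^*\xi_*(\sQQ\otimes1)=-\psi\,\sQQ\otimes1-\sQQ\otimes\psi',
\]
where $\psi$ and $\psi'$ are the cotangent classes at the node. The two
terms have different bidegrees. The second is nonzero modulo $3$-spin
relations, since $\psi'$ is nonzero in cohomology. Thus
$\xi_*(\sQQ\otimes1)\in\ChowRel_{4+h,27}\setminus\Spin_{4+h,27}$.

\smallskip\noindent\emph{Removing all markings.}
Let $g\ge490=4+(5+6+\cdots+31)$. Write $g=4+h_1+\cdots+h_{27}$ with distinct
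integers $h_i\ge5$, and consider the gluing map
\[
\xi:\Mbar_{4,27}\times\prod_{i=1}^{27}\Mbar_{h_i,1}\longrightarrow\Mbar_g,
\]
with graph $\Gamma$. Put $\alpha=\xi_*(\sQQ\otimes1)\in\ChowRel_{g,0}$. On
$\mathsf S_{h,1}$ define the linear functional
\[
L_h(\gamma)=\int_{\Mbar_{h,1}}\gamma\,\psi^{h-2}\lambda_h\lambda_{h-1}.
\]
It kills the $3$-spin relations, and it is supported in degree one. It also
kills all boundary classes, and $L_h(\psi)\ne0$; see \cite{Faber}.

Apply $1\otimes\bigotimes_iL_{h_i}$ to $\xi^*\alpha$. The excess
intersection formula is a sum over graphs with two contractions onto
$\Gamma$. Only graphs in which no tail of the first contraction degenerates
can contribute. Such a graph has a vertex of genus $h_i$ for each $i$.
Since $h_i>4$, the second contraction also sends these vertices to tails.
Together they account for the total genus of the tails, and each tail has
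positive genus. So each tail of the second contraction is a tree containing
exactly one of these vertices, and otherwise only rational vertices. As it
has no legs and a single outgoing edge, stability excludes rational
vertices. The $h_i$ are distinct, so the two contractions agree.

The only contribution is thus $\sQQ\cdot\prod_i(-\psi_i-\psi_i')$, where
$\psi_i'$ is the cotangent class on the $i$th tail. We obtain
\[
\Bigl(1\otimes\bigotimes_iL_{h_i}\Bigr)\xi^*\alpha
=-\prod_{i=1}^{27}L_{h_i}(\psi)\cdot\sQQ\notin\Spin_{4,27}.
\]
Hence $\alpha\notin\Spin_{g,0}$.
\end{proof}

\end{document}
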